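# Finitely generated q-Gaussian factors that are not free group factors

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $r<1$ there is a constant $C(r)$ such that the $q$-Gaussian factor on $d$ generators is not isomorphic to any free group factor when $|q|\le r$ and $q^2d\ge C(r)$. This gives a negative answer to the question whether all finitely generated $q$-Gaussian factors are free group factors. The result extends to multiparameter algebras and persists under free products. The proof uses normal ordering to correct small perturbations of the generators by a unitary conjugation. Such a correction is incompatible with the malleability of free group factors.

## 1. Introduction

Let $Q=(q_{ij})_{i,j\in I}$ be a real symmetric matrix with $\sup|q_{ij}|<1$. In the Fock representation of
$$a_ia_j^*-q_{ij}a_j^*a_i=\delta_{ij},$$
the operators $X_i=a_i+a_i^*$ generate a tracial von Neumann algebra $\Gamma_Q$ [BS]. If $|I|=d$ and all $q_{ij}$ equal $q$, this is the $q$-Gaussian algebra $\Gamma_q(\mathbb R^d)$ [BKS]. For $q=0$ it is $L(\mathbb F_d)$. It has been a long-standing question whether $\Gamma_q(\mathbb R^d)\cong L(\mathbb F_d)$ for all $-1<q<1$ and all finite $d\ge2$.

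### Previous results

* Guionnet and Shlyakhtenko [GS], using estimates of Dabrowski [Da], proved the isomorphism for $|q|<q_0(d)$, where $q_0(d)\to0$ as $d\to\infty$. Nelson and Zeng [NZ] extended this to matrices $Q$ with small entries.
* For all $q$ and finite $d\ge 2$, the algebra shares many properties of free group factors. It is a non-injective, strongly solid factor [No, Ri, Av], and it has the Akemann–Ostrand property [Sh, Ku]. Its generators have finite free Fisher information and maximal free entropy dimension [MS].
* For $d=\infty$ and $q\neq0$, Caspers [Ca] proved non-isomorphism with the free group factor, following the C\*-algebraic result of [BCKW]. Ding and Yang [DY] showed that $\Gamma_q(\ell^2)$ determines $q$. These proofs use a failure of the Akemann–Ostrand property that does not occur for finite $d$.

The problem for finite $d$ is recorded as open in the 2026 papers [AJW] and [DY]. To my knowledge, no factor $\Gamma_q(\mathbb R^d)$ with $|q|<1$ and $d<\infty$ was known to differ from the free group factors.

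### New results

Below, "free group factor" means any interpolated free group factor $L(\mathbb F_t)$, $1<t\le\infty$ [Dy, Ra].

**Theorem A.** *For every $0<r<1$ there is $C(r)<\infty$ with the following property. If $d$ is finite, $|q|\le r$ and*
$$q^2d\ge C(r),$$
*then $\Gamma_q(\mathbb R^d)$ is not a free group factor. Neither is $\Gamma_q(\mathbb R^d)*P$, for any tracial von Neumann algebra $P$. The $q$-Gaussian C\*-algebra on $d$ generators is not isomorphic to the one with $q=0$.*

Thus for each $q\ne0$ the isomorphism fails for all but finitely many $d$. Together with [GS], Theorem A shows that for each large $d$ the isomorphism class of $\Gamma_q(\mathbb R^d)$ depends on $q$.

**Theorem B.** *For $0<s\le r<1$ there is $d_0$ with the following property. Suppose that $I$ is countable, $|I|\ge d_0$, $|q_{ij}|\le r$ for all $i,j$, and $|q_{ij}|\ge s$ for $i\ne j$. Then $\Gamma_Q*P$ is not a free group factor for any tracial $P$, including $P=\mathbb C$.*

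Both theorems follow from the next one.

**Theorem C.** *For $0<r<1$ and $\kappa\ge1$ there is $\delta_0=\delta_0(r,\kappa)\in(0,1]$ with the following property. Let $I$ be countable and $|q_{ij}|\le r$. Suppose that a finite set $J\subset I$ of size $d$ and a real number $q$ with $0<|q|\le r$ satisfy*
$$|q_{jk}|\le\kappa|q|\quad(j,k\in J),\qquad |q_{jk}|\le\kappa q^2\quad(j\in J,\ k\notin J),\tag{H1}$$
$$\delta:=\frac1{|q|}\Big(\frac1{\sqrt d}+\frac1d\big\|(q_{ij}-q)_{i,j\in J}\big\|_{\rm op}\Big)\le\delta_0 .\tag{H2}$$
*Then $\Gamma_Q*P$ is not a free group factor for any tracial $P$, including $P=\mathbb C$.*

The constants are not optimized. The range between the theorem of [GS] and Theorem A remains undecided.

### Method

Meljanac, Perica and Svrtan [MPS] recover the number operator $\mathbf N$ from the generators by normal ordering. Their tools are twisted derivatives, expansions with inverse Gram matrices as coefficients, and $q$-commutators, in which one term of the twisted derivative cancels.

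Similar tools appear in our calculations with the operators $X_j$. For constant $q$, normal ordering gives two approximate identities with errors $O(d^{-1/2})$:
$$\frac1d\sum_jX_jzX_j\approx q^{\mathbf N}z,\qquad \frac1d\,\big(X_jX_i-qX_iX_j\big)_{i,j}\approx0 .$$
The first is known; see [BKS] and [DY, §2.1]. The second comes from a cancellation in the $q$-commutator.

The main new step is Proposition 7. If an automorphism of $\Gamma_Q*L(\mathbb F_\infty)$ moves the generators by $\eta$, then after a unitary conjugation their images lie within $O(\eta^{3/2}+\delta^{1/4})$ of $\Gamma_Q$. This gain lets us repeat Popa's doubling argument for malleable deformations [Po] arbitrarily often without accumulating error.

## 2. Fock space calculus

Fix the data of Theorem C, with $\delta\le1$. The letter $C$ denotes constants that depend only on $r$ and $\kappa$.

Let $\Lambda=I\sqcup I_1\sqcup I_2$, where $I_1$ and $I_2$ are countably infinite. Extend $Q$ by zero to $\Lambda\times\Lambda$. Condition (H1) still holds.

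### Standard facts

We recall the construction of [BS]. Put $T(e_i\otimes e_k)=q_{ik}e_k\otimes e_i$ on $\ell^2(\Lambda)^{\otimes2}$. For $\sigma\in S_n$, let $T_\sigma$ be the product of copies of $T$ along a reduced word for $\sigma$. The Gram operator $G_n=\sum_{\sigma}T_\sigma$ is strictly positive.

Let $\mathcal F_n$ be the Hilbert space with inner product $\langle G_n\,\cdot,\cdot\rangle$. Put $\mathcal F=\bigoplus_{n\ge0}\mathcal F_n$, and let $\Pi_n$ be the projection onto $\mathcal F_n$. Let $\mathcal P$ be the linear span of the words $e_w=e_{w_1}\otimes\dots\otimes e_{w_n}$. A *weight space* is the span of the rearrangements of one word. Distinct weight spaces are orthogonal.

The left and right creation operators are $a_i^*e_w=e_{iw}$ and $b_i^*e_w=e_{wi}$. The vacuum defines a faithful normal trace $\tau$ on
$$\widetilde M=W^*(X_i:i\in\Lambda).$$
We identify $L^2(\widetilde M)$ with $\mathcal F$, so that $\langle x,y\rangle=\tau(y^*x)$. Then $\mathcal P$ is the algebra of polynomials in the $X_i$. The map $x\mapsto x^*$ is the conjugate-linear reversal of words, and right multiplication by $X_i$ is $b_i+b_i^*$. For $x\in\widetilde M$, $\|x\|$ is the operator norm.

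A moment of the $X_i$ is a sum over pairings of equal indices, with a factor $q_{ik}$ for each crossing of an $i$-pair and a $k$-pair. Hence the $X_n$, $n\in I_1\sqcup I_2$, form a free semicircular family that is free from
$$M=W^*(X_i:i\in I)=\Gamma_Q .$$

Let $m:\mathcal P\otimes\mathcal P\to\mathcal P$ be concatenation, and put $\Xi_ie_w=\big(\prod_pq_{iw_p}\big)e_w$. The annihilation operators are twisted derivatives:
$$a_im=m(a_i\otimes1+\Xi_i\otimes a_i),\qquad b_im=m(1\otimes b_i+b_i\otimes\Xi_i).\tag{1}$$
They satisfy
$$a_ib_k=b_ka_i,\qquad a_ib_k^*=b_k^*a_i+\delta_{ik}\Xi_i.\tag{2}$$

Put $\gamma=\prod_{l\ge1}(1-r^l)^{-1}$. We have $G_{n+k}=(G_n\otimes G_k)R_{n,k}$, where $R_{n,k}$ is the sum of the $T_\sigma$ over minimal coset representatives. Its norm is at most the Gaussian binomial coefficient $\binom{n+k}{n}_r\le\gamma$. Thus $G_{n+k}^2\le\gamma^2(G_n\otimes G_k)^2$, and taking square roots gives $G_{n+k}\le\gamma\,G_n\otimes G_k$.

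So concatenation $m_{n,k}:\mathcal F_n\otimes\mathcal F_k\to\mathcal F_{n+k}$ has norm at most $\gamma^{1/2}$. The cases $n=1$ and $k=1$ give
$$\sum_ia_i^*a_i\le\gamma,\qquad\sum_ib_i^*b_i\le\gamma.\tag{3}$$
In particular $\|X_i\|\le C$.

### Products

The next lemma is a form of the Wick product formula (compare [BKS, Kr, No]). We include a proof because we need its commutation properties.

**Lemma 1.** *There is a linear map $K$ on $\mathcal P\otimes\mathcal P$ that commutes with every $a_i\otimes1$ and every $1\otimes b_i$, and satisfies*
$$xy=mK(x\otimes y),\qquad\|(\Pi_n\otimes\Pi_l)K(x\otimes y)\|_2\le\gamma\|x\|_2\|y\|_2 .$$

*Proof.* Let $\mathsf L(f)$ and $\mathsf R(f)$ denote left and right concatenation with $f$. Put
$$K=\sum_f\mathsf R(f^*)^*\otimes\mathsf L(f)^*,$$
where $f$ runs over a union of orthonormal bases of the weight spaces. In the basis of words, the coefficients of this expansion are the entries of the inverse Gram matrices. The sum is finite on each vector of $\mathcal P\otimes\mathcal P$.

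The first tensor factor is a polynomial in the $b_k$ and the second is a polynomial in the $a_k$. So (2) gives the commutation statement.

By (1), $[a_i,\mathsf R(g)]=\mathsf R(a_ig)\Xi_i$. Take adjoints and use $a_i(f^*)=(b_if)^*$. This gives
$$[K,a_i^*\otimes1]=(\Xi_i\otimes1)\sum_f\mathsf R((b_if)^*)^*\otimes\mathsf L(f)^*=(\Xi_i\otimes1)\sum_f\mathsf R(f^*)^*\otimes\mathsf L(b_i^*f)^* .$$
The second equality holds because $\mathsf R(g^*)^*\otimes\mathsf L(f)^*$ is linear in $g$ and conjugate-linear in $f$. Since $\mathsf L(b_i^*f)=\mathsf L(f)a_i^*$, the commutator equals $(\Xi_i\otimes a_i)K$.

Now (1) gives $mK(X_i\otimes1)=X_imK$. Also $mK(1\otimes y)=y$. Induction on the length of a monomial $x$ gives $mK(x\otimes y)=xy$.

Finally,
$$\sum_f\|\Pi_n\mathsf R(f^*)^*x\|_2^2=\sum_k\|m_{n,k}^*\Pi_{n+k}x\|_2^2\le\gamma\|x\|_2^2 .$$
Likewise $\sum_f\|\Pi_l\mathsf L(f)^*y\|_2^2\le\gamma\|y\|_2^2$. The norm bound follows by Cauchy–Schwarz. ∎

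Lemma 1 and density give the first inequality below. The second, which is Bożejko's inequality [Bo], follows from it by duality:
$$\|\Pi_n(xy)\|_2\le C(n+1)\|x\|_2\|y\|_2\quad(x,y\in\widetilde M),\qquad\|\xi\|\le C(n+1)\|\xi\|_2\quad(\xi\in\mathcal F_n).\tag{4}$$

We also need a second-order Leibniz rule. Its role resembles that of the Cotlar identity in [MR].

**Lemma 2.** *For $x,y\in\mathcal P$,*
$$a_jb_j(xy)=b_j\big((a_jx)y\big)+a_j\big(x(b_jy)\big)-(a_jx)(b_jy)+S_j(x,y),$$
*where $S_j(x,y)=m(\Xi_jb_j\otimes a_j\Xi_j)K(x\otimes y)$.*

*Proof.* By (1),
$$a_jb_jm-a_jm(1\otimes b_j)=m(a_jb_j\otimes\Xi_j)+m(\Xi_jb_j\otimes a_j\Xi_j),$$
$$b_jm(a_j\otimes1)-m(a_j\otimes b_j)=m(b_ja_j\otimes\Xi_j).$$
Subtract, using $a_jb_j=b_ja_j$. Apply the result to $K(x\otimes y)$ and use Lemma 1. ∎

## 3. Estimates for averages over the generators

We write $\mathbb E$ for the average over indices in $J$. A *tuple* is a family indexed by $J$, and
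$$\|y\|_{\rm av}=\big(\mathbb E_j\|y_j\|_2^2\big)^{1/2}.$$
From now on $X=(X_j)_{j\in J}$, which is an orthonormal tuple. In an equation between tuples, $O(t)$ denotes a tuple with $\|\cdot\|_{\rm av}\le Ct$. By (H2),
$$d^{-1/2}\le\delta|q|,\qquad d^{-1}+|q|d^{-1/2}\le2\delta q^2.\tag{5}$$

Put $\Xi=\mathbb E_j\Xi_j$. In the setting of Theorem A, $\Xi$ is the conditional expectation onto $M$ followed by $q^{\mathbf N}$. In general $\Xi1=1$, and the range of $\Xi$ lies in $L^2(M)$.

Let $\Pi_J$ be the projection onto $\operatorname{span}\{X_j:j\in J\}$. Each $\Xi_j$ is a real scalar on each weight space. So for $j\in J$, (H1) gives
$$\|\Xi_j\Pi_n\|\le\min(r^n,\kappa|q|r^{n-1})\quad(n\ge1),\tag{6}$$
$$\|\Xi_j(\Pi_1-\Pi_J)\|\le\kappa q^2,\qquad\|\Xi_j\Pi_n\|\le\kappa^2q^2r^{n-2}\quad(n\ge2).\tag{7}$$
By (4) and (6), $\Xi$ maps $\mathcal F$ into $M$, and
$$\|\Xi z\|\le C\|z\|_2,\qquad\|\Xi z\|\le C|q|\,\|z\|_2\ \text{ if }\tau(z)=0.\tag{8}$$

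**Lemma 3.** *Define $\Theta(z)=\mathbb E_jX_jzX_j$ and $D=\mathbb E_ja_jb_j$. As operators on $\mathcal F$,*
$$\|\Theta-\Xi-D-D^*\|\le Cd^{-1},\qquad\|\Theta-\Xi\|\le Cd^{-1/2},\qquad\|\mathbb E_jX_j^2-1\|\le Cd^{-1/2}.$$

*Proof.* Normal ordering gives
$$\Theta=\Xi+D+D^*+\mathbb E_j(a_j^*b_j+b_j^*a_j),\qquad X_j^2=1+a_j^2+a_j^{*2}+(1+q_{jj})a_j^*a_j.$$
Use (3) and the inequality $\|\sum u_jv_j\|\le\|\sum u_ju_j^*\|^{1/2}\|\sum v_j^*v_j\|^{1/2}$. The sums over $J$ of $a_j^*b_j$ and of $(1+q_{jj})a_j^*a_j$ have norm at most $C$. The sums of $a_jb_j$ and of $a_j^2$ have norm at most $C\sqrt d$. The remaining terms are adjoints of these. ∎

**Lemma 4.** *For every tuple $z$ in $\mathcal F$,*
$$\Big\|\big(\mathbb E_j(X_jX_i-qX_iX_j)z_j\big)_{i\in J}\Big\|_{\rm av}\le C\delta|q|\,\|z\|_{\rm av}.$$

*Proof.* We must show that the operator matrix with $(i,j)$ entry $X_jX_i-qX_iX_j$ has norm at most $C\delta|q|d$. In normal order this entry is
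$$(a_ja_i-qa_ia_j)+(a_j^*a_i^*-qa_i^*a_j^*)+(1-qq_{ij})a_j^*a_i+(1-q)\delta_{ij}+(q_{ij}-q)a_i^*a_j .$$
Consider the five corresponding matrices.

By (3), each column ($j$ fixed) of the first and third matrices has norm at most $C$. So these two matrices have norm at most $C\sqrt d$. The second matrix is the adjoint of the first. The fourth has norm at most $2$. The fifth is
$$\operatorname{diag}(a_i^*)\,(q_{ij}-q)_{i,j}\,\operatorname{diag}(a_j),$$
which has norm at most $\gamma\|(q_{ij}-q)\|_{\rm op}$. The definition of $\delta$ gives the result. ∎

The next two lemmas control a nonlinear error term. Their precision gives the scale $q^2d$ in Theorem A.

**Lemma 5.** *Let $y,z$ be tuples in the unit ball of $\widetilde M$, and put $V_j=\mathbb E_i\,y_iX_jz_i$. Then*
$$\|V\|_{\rm av}^2\le2\,\mathbb E_{i,k}\big|\langle\Xi(z_iz_k^*),y_i^*y_k\rangle\big|+C\delta q^2 .$$

*Proof.* Both sides are continuous for $\|\cdot\|_2$ on bounded sets. By Kaplansky's density theorem we may assume that all entries lie in $\mathcal P$.

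Put $w_{ik}=y_i^*y_k$. By traciality,
$$\|V\|_{\rm av}^2=\mathbb E_{i,k}\langle\Theta(z_iz_k^*),w_{ik}\rangle.\tag{9}$$
We claim that
$$\big|\mathbb E_{i,k}\langle D(z_iz_k^*),w_{ik}\rangle\big|\le C\big(d^{-1/2}\|V\|_{\rm av}+d^{-1}+|q|d^{-1/2}\big).\tag{10}$$
Expand $a_jb_j(z_iz_k^*)$ by Lemma 2. We estimate the four terms using the following consequence of (3):
$$\mathbb E_j\|a_j\xi\|_2^2\le\frac\gamma d\|\xi\|_2^2,\qquad\mathbb E_j\|b_j\xi\|_2^2\le\frac\gamma d\|\xi\|_2^2 .$$

*First term.* Since $b_j^*w=wX_j-b_jw$,
$$\mathbb E_{i,j,k}\big\langle b_j((a_jz_i)z_k^*),w_{ik}\big\rangle=\mathbb E_{i,j}\langle a_jz_i,y_i^*V_j\rangle-\mathbb E_{i,j,k}\langle(a_jz_i)z_k^*,b_jw_{ik}\rangle .$$
By Cauchy–Schwarz, its modulus is at most $Cd^{-1/2}\|V\|_{\rm av}+Cd^{-1}$.

*Second term.* Since $a_j^*w=X_jw-a_jw$,
$$\mathbb E_{i,j,k}\big\langle a_j(z_i\,b_j(z_k^*)),w_{ik}\big\rangle=\mathbb E_{j,k}\langle b_j(z_k^*),V_j^*y_k\rangle-\mathbb E_{i,j,k}\langle z_i\,b_j(z_k^*),a_jw_{ik}\rangle .$$
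The same bound applies.

*Third term.* Since $\|w_{ik}\|\le1$,
$$\big|\langle(a_jz_i)\,b_j(z_k^*),w_{ik}\rangle\big|\le\|a_jz_i\|_2\|b_j(z_k^*)\|_2 .$$
The average of the right side is at most $Cd^{-1}$.

*Fourth term.* Let $\zeta_{nl}=(\Pi_n\otimes\Pi_l)K(z_i\otimes z_k^*)$, so that $\|\zeta_{nl}\|_2\le\gamma$. Only $n,l\ge1$ contribute to $S_j$. By (6),
$$\mathbb E_j\|S_j(z_i,z_k^*)\|_2\le C|q|\sum_{n,l\ge1}r^{n+l-2}\,\mathbb E_j\|(b_j\otimes1)\zeta_{nl}\|_2\le C|q|d^{-1/2}.$$

This proves (10). Replacing $(y,z)$ by $(z^*,y^*)$ replaces $V$ by $V^*$ and interchanges $z_iz_k^*$ with $w_{ik}$. So (10) also holds with $D^*$ in place of $D$.

Now (9), Lemma 3 and (5) give
$$\|V\|_{\rm av}^2\le\mathbb E_{i,k}|\langle\Xi(z_iz_k^*),w_{ik}\rangle|+Cd^{-1/2}\|V\|_{\rm av}+C\delta q^2 .$$
The middle term is at most $\frac12\|V\|_{\rm av}^2+Cd^{-1}$, and the lemma follows. ∎

Call a tuple $y$ *$c$-regular* if $\|y_i\|\le c$ for all $i$ and
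$$\sum_i|\langle\xi,y_i\rangle|^2\le c^2\|\xi\|_2^2\qquad(\xi\in\mathcal F).$$
If $y$ is $c$-regular, so is $y^*$.

**Lemma 6.** *Let $\theta$ be a trace-preserving automorphism of $\widetilde M$. Put $Z=\theta(X)-X$ and $\eta=\|Z\|_{\rm av}$. For every $1$-regular tuple $y$,*
$$\Big\|\big(\mathbb E_i\,y_iX_jZ_i\big)_{j\in J}\Big\|_{\rm av}\le C|q|\big(\eta\|y\|_{\rm av}+\delta^{1/2}\big).$$

*Proof.* The tuple $Z$ is self-adjoint. It is $C$-regular because $X$ and $\theta(X)$ are orthonormal and bounded. By Lemma 5, applied to $y$ and a fixed multiple of $Z$, it suffices to prove
$$\mathbb E_{i,k}|\langle\Xi(Z_iZ_k),y_i^*y_k\rangle|\le Cq^2\big(\eta^2\|y\|_{\rm av}^2+\delta\big).\tag{11}$$
Write $\Xi=\Pi_0+\Xi\Pi_J+\Xi'$.

*The part $\Pi_0$.* By regularity, it contributes at most
$$\big(\mathbb E_{i,k}|\langle Z_i,Z_k\rangle|^2\big)^{1/2}\big(\mathbb E_{i,k}|\langle y_k,y_i\rangle|^2\big)^{1/2}\le Cd^{-1}.$$

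*The part $\Xi\Pi_J$.* We have $X_iX_k=e_{ik}+\delta_{ik}1$ and $G_2\le2$. Therefore
$$\sum_{i,k\in J}|\tau(X_iX_kx)|^2\le2\|x\|_2^2\qquad\text{whenever }\tau(x)=0.$$
The same holds with $\theta(X)$ in place of $X$.

Expand $\tau(X_lZ_iZ_k)$ into four traces. In each one, two of the three factors come from the same tuple, either $X$ or $\theta(X)$. These two factors are cyclically adjacent, and the third has trace zero and $L^2$-norm one. Hence
$$\sum_{i,k\in J}\|\Pi_J(Z_iZ_k)\|_2^2=\sum_{i,k,l\in J}|\tau(X_lZ_iZ_k)|^2\le Cd.$$
By (6) and Cauchy–Schwarz, this part contributes at most $C|q|d^{-1/2}$.

*The part $\Xi'$.* It commutes with each $\Pi_n$, and (7) gives $\|\Xi'\Pi_n\|\le Cq^2r^n$. By (4),
$$|\langle\Xi'(Z_iZ_k),y_i^*y_k\rangle|\le Cq^2\sum_n(n+1)^2r^n\,\|Z_i\|_2\|Z_k\|_2\|y_i\|_2\|y_k\|_2 .$$
The average of the right side is at most $Cq^2\eta^2\|y\|_{\rm av}^2$.

Adding the three bounds and using (5) proves (11). ∎

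## 4. Correcting an automorphism

**Proposition 7.** *There is $C_0=C_0(r,\kappa)$ with the following property. Let $\theta$ be a trace-preserving automorphism of $\widetilde M$, and put $\eta=\|\theta(X)-X\|_{\rm av}$. Then there are a unitary $u\in\widetilde M$ and a tuple $B$ in $M$ such that*
$$\|u\theta(X)u^*-B\|_{\rm av}\le C_0\big(\eta^{3/2}+\delta^{1/4}\big).$$

*Proof.* Note that $\eta\le2$. Put
$$X'=\theta(X),\qquad Z=X'-X,\qquad h=\mathbb E_jX_jX_j',\qquad A_i=q^{-1}\Xi Z_i .$$
We will take $u$ from the polar decomposition of $h$, and $B=X+A$.

Since $\tau(Z_i)=0$, (8) gives
$$A_i\in M,\qquad\|A_i\|\le C\|Z_i\|_2.\tag{12}$$
Since $h-1=\mathbb E_jX_jZ_j+(\mathbb E_jX_j^2-1)$, Lemma 3 gives
$$\|h\|\le C,\qquad\|h-1\|_2\le C(\eta+\delta).\tag{13}$$

**Step 1: $h$ intertwines $X'$ and $X$, up to $A$.** Define
$$W_i=hX_i'-X_ih-A_i.\tag{14}$$
We show that
$$\|W\|_{\rm av}\le C(\eta^2+\delta^{1/4}).\tag{15}$$

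Lemma 4 with $z=X'$ gives
$$\mathbb E_jX_jX_iX_j'=qX_ih+O(\delta|q|).$$
Since $\theta$ preserves the trace, Lemma 4 also holds with $X'$ in place of $X$. Apply that version with $z=X$ and take adjoints:
$$\mathbb E_jX_jX_i'X_j'=qhX_i'+O(\delta|q|).$$
Subtracting gives
$$q(hX_i'-X_ih)=\mathbb E_jX_jZ_iX_j'+O(\delta|q|)=\Theta(Z_i)+\mathbb E_jX_jZ_iZ_j+O(\delta|q|).$$
By Lemma 3 and (5), $\Theta(Z_i)=qA_i+O(\delta|q|)$. Therefore
$$qW_i=\mathbb E_jX_jZ_iZ_j+O(\delta|q|).\tag{16}$$

The tuple $W$ is $C$-regular. Indeed, its entries are bounded by (12) and (13). Also $W_i=T_1X_i'-T_2X_i$, where
$$T_1\xi=h\xi-q^{-1}\Xi(1-\Pi_0)\xi,\qquad T_2\xi=\xi h-q^{-1}\Xi(1-\Pi_0)\xi .$$
These operators have norm at most $C$ on $\mathcal F$, and both $X$ and $X'$ are orthonormal.

Pair (16) with $W_i$ and average over $i$. With $V_j=\mathbb E_iW_i^*X_jZ_i$, we obtain
$$|q|\,\|W\|_{\rm av}^2\le|\mathbb E_j\tau(V_jZ_j)|+C\delta|q|\le\eta\|V\|_{\rm av}+C\delta|q| .$$
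Apply Lemma 6 to a fixed multiple of $W^*$, and divide by $|q|$:
$$\|W\|_{\rm av}^2\le C\eta^2\|W\|_{\rm av}+C\delta^{1/2}.$$
This implies (15).

**Step 2: $h$ is close to a unitary.** Put $g=hh^*-1$ and $\varepsilon=\eta^{3/2}+\delta^{1/4}$. We show that
$$\|g\|_2\le C\varepsilon.\tag{17}$$

Multiply (14) on the right by $X_i$ and average. Since $\mathbb E_iX_i'X_i=h^*$, we get
$$hh^*=\Theta(h)+\mathbb E_iA_iX_i+\mathbb E_iW_iX_i .$$
Thus $g=g_1+g_2$, where
$$g_1=\Xi(h-1)+\mathbb E_iA_iX_i,\qquad g_2=(\Theta-\Xi)h+\mathbb E_iW_iX_i .$$
By (8), (12) and (13), we have the operator norm bound $\|g_1\|\le C(\eta+\delta)$. By Lemma 3 and (15), $\|g_2\|_2\le C(\eta^2+\delta^{1/4})$.

On the other hand, expanding $\mathbb E_jZ_j^2$ gives
$$g=(h-1)(h-1)^*-\mathbb E_jZ_j^2+(\mathbb E_jX_j^2-1)+\theta(\mathbb E_jX_j^2-1).$$
Hence $\|g\|_1\le C(\eta^2+\delta)$. Since $g$ is self-adjoint,
$$\|g\|_2^2\le\|g\|_1\|g_1\|+\|g\|_2\|g_2\|_2\le C(\eta^3+\delta)+C(\eta^2+\delta^{1/4})\|g\|_2 .$$
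This implies (17).

**Step 3: conjugation.** Since $\widetilde M$ is finite, $h=(hh^*)^{1/2}u$ for some unitary $u\in\widetilde M$. The inequality $|\sqrt t-1|\le|t-1|$ for $t\ge0$, together with (17) and (13), gives
$$\|h-u\|_2\le C\varepsilon,\qquad\|u-1\|_2\le C(\eta+\varepsilon).$$
By (14),
$$uX_i'u^*-X_i-A_i=\big(W_i+(u-h)X_i'-X_i(u-h)\big)u^*+A_i(u^*-1).$$
The first term is $O(\varepsilon)$ by (15). By (12), the second is $O(\eta\|u-1\|_2)$, which is also $O(\varepsilon)$. Since $X+A$ is a tuple in $M$, the proof is complete. ∎

## 5. Proofs of the theorems

### Proof of Theorem C

Suppose that $M*P$ is a free group factor.

**Reduction.** We have $L(\mathbb F_t)*L(\mathbb F_\infty)\cong L(\mathbb F_\infty)$ for $1<t\le\infty$ [Dy, Ra]. After replacing $P$ by $P*L(\mathbb F_\infty)$, we may therefore assume $M*P\cong L(\mathbb F_\infty)$. Regrouping an infinite free product gives
$$L(\mathbb F_\infty)\cong(M*P)*(M*P)*\cdots\cong M*(P*M)*(P*M)*\cdots\cong M*L(\mathbb F_\infty).$$
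These isomorphisms preserve traces, because a II$_1$ factor has a unique trace. Consequently
$$M_1=W^*(X_i:i\in I\sqcup I_1)\cong M*L(\mathbb F_\infty)$$
is generated by a countably infinite free standard semicircular family. Index this family as $(s_n)_{n\in I_2}$.

**The deformation.** The elements $s_n$ and $X_n$, $n\in I_2$, together form a free standard semicircular family that generates $\widetilde M$. Orthogonal transformations of such a family induce trace-preserving automorphisms [VDN]. Following Popa [Po], define
$$\alpha_t(s_n)=\cos t\;s_n+\sin t\;X_n,\qquad\alpha_t(X_n)=-\sin t\;s_n+\cos t\;X_n,$$
$$\beta(s_n)=s_n,\qquad\beta(X_n)=-X_n\qquad(n\in I_2).$$
The group $(\alpha_t)$ is pointwise $\|\cdot\|_2$-continuous, and $\beta\alpha_t=\alpha_{-t}\beta$. The automorphism $\beta$ fixes $M_1\supset M$ pointwise. Also $\alpha_{\pi/2}(M_1)=M_2$, where $M_2=W^*(X_n:n\in I_2)$.

For the tuple $X=(X_j)_{j\in J}$, put
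$$\Delta(t)=\inf_{v\in\mathcal U(\widetilde M)}\|v\alpha_t(X)v^*-X\|_{\rm av}.$$
Choose $\eta_0\in(0,1]$ with $C_0\eta_0^{1/2}\le1/8$. Require $\delta_0$ to satisfy $C_0\delta_0^{1/4}\le\eta_0/8$.

**Doubling.** We claim that $\Delta(t)<\eta_0$ implies $\Delta(2t)\le\eta_0/2$.

Choose a unitary $v$ with $\|v\alpha_t(X)v^*-X\|_{\rm av}<\eta_0$, and apply Proposition 7 to $\theta=\operatorname{Ad}v\circ\alpha_t$. We obtain a unitary $w$ and a tuple $B$ in $M$ with
$$\|w\alpha_t(X)w^*-B\|_{\rm av}\le\eta_0/4 .$$
Apply $\beta$, which fixes $B$ and $X$:
$$\|\beta(w)\alpha_{-t}(X)\beta(w)^*-B\|_{\rm av}\le\eta_0/4 .$$
So a unitary conjugate of $\alpha_t(X)$ lies within $\eta_0/2$ of $\alpha_{-t}(X)$. Applying $\alpha_t$ proves the claim.

By continuity, $\Delta(2^{-n}\pi/2)<\eta_0$ for some $n$. Applying the claim $n$ times gives
$$\Delta(\pi/2)<1.\tag{18}$$

**The contradiction.** Put $Y=\alpha_{\pi/2}(X)$, a self-adjoint tuple in $M_2$. Let $\rho(Y_j)$ be right multiplication by $Y_j$.

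For $j\in J$ and $n\in I_2$, (2) shows that $a_j$ commutes with $b_n+b_n^*$. Hence $a_j$ commutes with right multiplication by every element of $M_2$. The map $z\mapsto\mathbb E_jX_jzY_j$ on $\mathcal F$ is therefore $F+F^*$, where
$$F=\mathbb E_j\,a_j^*\rho(Y_j).$$
By (3) and (5), $\|F\|\le Cd^{-1/2}\le C\delta$. For every unitary $v\in\widetilde M$ it follows that
$$\|vYv^*-X\|_{\rm av}^2=2-2\langle(F+F^*)v,v\rangle\ge2-C\delta .$$
If $\delta_0$ is small enough in terms of $r$ and $\kappa$, this gives $\Delta(\pi/2)\ge1$, contradicting (18). ∎

### Proof of Theorem A

Take $J=I$ and $\kappa=1$ in Theorem C. Then (H1) holds and $\delta=(q^2d)^{-1/2}$. So $C(r)=\delta_0(r,1)^{-2}$ gives the statements about von Neumann algebras.

The C\*-algebra of $d\ge2$ free semicircular elements has a unique tracial state (see, for example, [AJW]). An isomorphism with the $q$-Gaussian C\*-algebra would therefore preserve the vacuum traces. It would then extend to an isomorphism $L(\mathbb F_d)\cong\Gamma_q(\mathbb R^d)$, which we have excluded. ∎

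### Proof of Theorem B

Put $\kappa=s^{-2}$ and $\delta_0=\delta_0(r,\kappa)$. Choose $d\ge 2$ with $d^{-1/2}+2/d\le s\delta_0/2$.

Partition $[-r,-s]\cup[s,r]$ into finitely many intervals of length at most $s\delta_0/2$. Colour each pair $\{i,j\}$, $i\ne j$, by the interval that contains $q_{ij}$. By Ramsey's theorem there is $d_0=d_0(r,s)$ such that $|I|\ge d_0$ guarantees a monochromatic set $J$ of size $d$.

Choose $q$ in the corresponding interval. Condition (H1) holds because $\kappa|q|\ge\kappa q^2\ge1$. Estimating row sums gives
$$\|(q_{ij}-q)_{i,j\in J}\|_{\rm op}\le2+ds\delta_0/2 .$$
So (H2) holds, and Theorem C applies. ∎

## References

[AJW] T. Amrutam, D. Jekel, M. Wasilewski, *Simplicity of q-Gaussian C\*-algebras*, arXiv:2606.10723.

[Av] S. Avsec, *Strong solidity of the q-Gaussian algebras for all −1<q<1*, arXiv:1110.4918.

[BCKW] M. Borst, M. Caspers, M. Klisse, M. Wasilewski, *On the isomorphism class of q-Gaussian C\*-algebras for infinite variables*, arXiv:2202.13640.

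[BKS] M. Bożejko, B. Kümmerer, R. Speicher, *q-Gaussian processes: non-commutative and classical aspects*, Comm. Math. Phys. 185 (1997).

[Bo] M. Bożejko, *Ultracontractivity and strong Sobolev inequality for q-Ornstein–Uhlenbeck semigroup (−1<q<1)*, Infin. Dimens. Anal. Quantum Probab. Relat. Top. 2 (1999).

[BS] M. Bożejko, R. Speicher, *Completely positive maps on Coxeter groups, deformed commutation relations, and operator spaces*, Math. Ann. 300 (1994).

[Ca] M. Caspers, *On the isomorphism class of q-Gaussian W\*-algebras for infinite variables*, C. R. Math. 361 (2023).

[Da] Y. Dabrowski, *A free stochastic partial differential equation*, Ann. Inst. Henri Poincaré Probab. Stat. 50 (2014).

[DY] C. Ding, Z. Yang, *Non-isomorphism of q-Gaussian von Neumann algebras in infinite variables*, arXiv:2609.07052.

[Dy] K. Dykema, *Interpolated free group factors*, Pacific J. Math. 163 (1994).

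[GS] A. Guionnet, D. Shlyakhtenko, *Free monotone transport*, Invent. Math. 197 (2014).

[Kr] I. Królak, *Wick product for commutation relations connected with Yang–Baxter operators and new constructions of factors*, Comm. Math. Phys. 210 (2000).

[Ku] A. Kuzmin, *CCR and CAR algebras are connected via a path of Cuntz–Toeplitz algebras*, Comm. Math. Phys. 399 (2023).

[MPS] S. Meljanac, A. Perica, D. Svrtan, *The energy operator for a model with a multiparametric infinite statistics*, arXiv preprint, April 2003.

[MR] T. Mei, É. Ricard, *Free Hilbert transforms*, Duke Math. J. 166 (2017).

[MS] A. Miyagawa, R. Speicher, *A dual and conjugate system for q-Gaussians for all q*, arXiv:2203.00547.

[No] A. Nou, *Non injectivity of the q-deformed von Neumann algebra*, Math. Ann. 330 (2004).

[NZ] B. Nelson, Q. Zeng, *An application of free transport to mixed q-Gaussian algebras*, arXiv:1507.04824.

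[Po] S. Popa, *Some rigidity results for non-commutative Bernoulli shifts*, J. Funct. Anal. 230 (2006); and *On Ozawa's property for free group factors*, Int. Math. Res. Not. (2007).

[Ra] F. Rădulescu, *Random matrices, amalgamated free products and subfactors of the von Neumann algebra of a free group, of noninteger index*, Invent. Math. 115 (1994).

[Ri] É. Ricard, *Factoriality of q-Gaussian von Neumann algebras*, Comm. Math. Phys. 257 (2005).

[Sh] D. Shlyakhtenko, *Some estimates for non-microstates free entropy dimension with applications to q-semicircular families*, Int. Math. Res. Not. (2004).

[VDN] D. Voiculescu, K. Dykema, A. Nica, *Free Random Variables*, CRM Monograph Series 1, Amer. Math. Soc., 1992.
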